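\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=red,linkcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PM}{\mathsf{PM}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\spn}{span}

\title{Partial Match with $c\log n$ Wildcards in Query Time $n^{1-1/O(\log c)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{Partial Match} problem, one stores $n$ points of $\{0,1\}^d$ in order to search for patterns with wildcards. For patterns with at most $w=c\log n$ wildcards and any $d\le n^{0.1}$, Andoni, Jiang and Weinstein (2025) gave a data structure with space $O(n^{1.1})$ and expected query time $n^{1-1/O(c\log^2 c)}$. We obtain worst-case query time $n^{1-1/O(\log c)}$ in the same space. The saving $1/O(\log c)$ is that of the fastest known \emph{offline} algorithm for Orthogonal Vectors, which needs the whole dimension to be $c\log n$. It also goes past the $n^{1-O(1/\sqrt c)}$ lower bound for list-of-points data structures.

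The main tool is an online version of the polynomial method. We preprocess a large collection of degree-$k$ polynomials in $D$ variables over $\F_2$, with space about $\binom Dk^{O(1)}$ each, so that all of them can be evaluated at a \emph{single} query point in time $D^{O(\log\log D)}$ each, whatever $k$ is. A second tool is a randomized $k$-d tree that reduces partial match with $w=c\log n$ wildcards to partial match in dimension $O(c^2w)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Many search tasks ask us to store a high-dimensional dataset so that we can later tell quickly whether some stored point fits a given pattern. One of the oldest, already studied by Rivest \cite{Riv76}, is search with wildcards.

\begin{definition}[Partial Match]
A point $x\in\{0,1\}^d$ \emph{matches} a pattern $y\in\{0,1,\star\}^d$ if $x_v=y_v$ whenever $y_v\ne\star$. In the problem $\PM_{n,d,w}$ we store $n$ points of $\{0,1\}^d$. A query is a pattern with at most $w$ wildcards $\star$, and it asks whether some stored point matches it.
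\end{definition}

When $w=d$, this is the online form of the Orthogonal Vectors problem (OV), up to a factor of two in the dimension. In the offline form, $n$ queries are given at once. For $d=c\log n$, Abboud, Williams and Yu \cite{AWY15} solved the offline problem in time
\begin{equation}\label{eq:offline}
n^{2-1/O(\log c)},
\end{equation}
and Chan and Williams \cite{CW16} derandomized their algorithm. Both use the polynomial method. They represent groups of points by low-degree polynomials, and then evaluate all the polynomials on all the queries by fast rectangular matrix multiplication. That last step gains nothing on a single query.

\paragraph{Problem Status.}
The known online bounds depend much more strongly on $c$. For $d=c\log n$, Chan \cite{Cha19} achieved expected query time $n^{1-1/O(c\log c)}$ in space $n^{1+\epsilon}$, following earlier work of Charikar, Indyk and Panigrahy \cite{CIP02}. Gajulapalli, Golovnev, King and Saraogi \cite{GGKS26} recently matched Chan's bound deterministically. They also obtained $n^{1-1/O(\log c)}$ when the dataset is uniformly random.

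In the sparse case, only the number of wildcards $w=c\log n$ is small. The data structure of Cole, Gottlieb and Lewenstein \cite{CGL04} has query time about $2^w=n^c$. Andoni, Jiang and Weinstein \cite{AJW25} gave the first sublinear bound for every constant $c$: for $d\le n^{0.1}$, they achieve space $O(n^{1.1})$ and expected query time
\begin{equation}\label{eq:ajw}
n^{1-1/O(c\log^2c)}.
\end{equation}
They also proved that polynomial-size data structures in the list-of-points model need query time $n^{1-O(1/\sqrt c)}$. They read this as evidence that online savings may have to be polynomially small in $c$, unlike the offline savings in Eq.~\eqref{eq:offline}.

\subsection{Our results}

\paragraph{Our result 1: Partial Match at the offline rate.}
We show that a single query can be answered at the per-query cost of Eq.~\eqref{eq:offline}, even in the sparse case.

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]\label{thm:main-informal}
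Let $2\le c\le 2^{(\log n)^{0.49}}$, $w=c\log n$ and $d\le n^{0.1}$. There is a word-RAM data structure for $\PM_{n,d,w}$ with space $O(n^{1.1})$ and worst-case query time
\[
n^{1-1/O(\log c)}.
\]
It can also report all the matches, in additional time $w^{O(\log\log w)}=n^{o(1)}$ per match.
\end{theorem}

The construction is randomized and takes expected time $O(n^{1.1}d)$. With probability at least $1-1/n$, it produces a data structure whose deterministic query algorithm is correct on \emph{every} query. For comparison, Eq.~\eqref{eq:ajw} is proved for $c\le \log n/(10(\log\log n)^4)$, with preprocessing time $O(n^{2.1}d)$.

Running $n$ queries recovers Eq.~\eqref{eq:offline} and extends it to the sparse case. For the same reason, a saving of $\omega(1/\log c)$ with this preprocessing time would improve on the best known algorithm for offline OV. Theorem~\ref{thm:main-informal} also shows that the list-of-points lower bound does not extend to general data structures.

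\paragraph{Our result 2: An online polynomial method.}
A degree-$k$ polynomial in $D$ variables has about $\binom Dk$ coefficients. We show that, for a large enough collection of polynomials, the amortized cost of evaluation at one point does not depend on this number.

\begin{theorem}[Informal version of Theorem~\ref{thm:batch}]\label{thm:batch-informal}
Let $D/k$ be at least a large constant, and let $\Lambda=(D/k)^kD^{\log\log D}$. Any $N$ polynomials of degree at most $k$ in $D$ variables over $\F_2$ can be stored in space $N\Lambda^{O(1)}$, so that their $N$ values at a query point of $\F_2^D$ can be computed in time $N\cdot D^{O(\log\log D)}+\Lambda^{O(1)}$.
\end{theorem}

The exponents in $\Lambda^{O(1)}$ are absolute constants. This is what gives $O(\log c)$ in Theorem~\ref{thm:main-informal}, with no lower-order loss.

\paragraph{Our result 3: Few wildcards are no harder than few dimensions.}
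The last ingredient removes the ambient dimension. It replaces $c$ by $O(c^3)$, which changes $\log c$ only by a constant factor.

\begin{theorem}[Informal version of Theorem~\ref{thm:tree}]\label{thm:tree-informal}
Any $n$ points of $\{0,1\}^d$ can be randomly partitioned into cells, each of which varies in only $O(c^3\log n)$ coordinates, so that a query with at most $c\log n$ wildcards has to inspect $O(n^{0.55})$ cells in expectation.
\end{theorem}

\subsection{Technical Overview}

After Theorem~\ref{thm:tree-informal}, the dimension is $D=\poly(c)\log n$. As in \cite{AWY15}, a group of about $2^k$ points can then be tested by a few random polynomials of degree $k$ in the query. For $k=\Theta(\log n/\log c)$ we have $\Lambda^{O(1)}\le n^{\epsilon}$, and Theorem~\ref{thm:batch-informal} tests all groups in time close to $n/2^k$. We now outline the two tools.

\subsubsection{Evaluating many polynomials by table lookups}

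The data structure consists of $R$ tables. A query $y$ reads one entry of each table, at an address that is a short linear hash of $y$. It then applies a fixed linear map to these $R$ values, and obtains the values of nearly $R$ polynomials.

Here is the basic identity. Give each query bit $y_t$ a vector $\xi_t$ of three formal variables, and let the address be $z=\sum_ty_t\xi_t$. Consider
\[
\Psi_t=\sum_{T\subseteq[3],\ |T|\ge2}\ \prod_{s\in T}z_s\prod_{s\notin T}(\xi_{t,s}-z_s).
\]
If $y_t=0$, then $z$ does not involve $\xi_t$. If $y_t=1$, then $\xi_t-z$ does not involve $\xi_t$. In both cases
\[
\Psi_t=y_t\cdot\xi_{t,1}\xi_{t,2}\xi_{t,3}+(\text{terms of degree at most $1$ in $\xi_t$}).
\]
So, from the address alone, we can multiply a monomial by any one query bit. The price is an error term whose degree in $\xi_t$ is unusually low. With more variables per bit, such terms lie in a small subspace, and we can work modulo that subspace. The tables correspond to the points at which $\xi$ is evaluated. We make this efficient in three phases.

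\paragraph{Phase 1 (Sharing the variables):}
For $m$ query bits we can afford only $O(\log m)$ formal variables in total. We give each bit its own coordinate system on the same variables. The address is built so that, in the coordinates of bit $t$, the contributions of all other bits have low degree.

\paragraph{Phase 2 (One digit per factor):}
To multiply by a product of $j$ bits, we write the exponents of a monomial in a constant base and apply the identity to a different digit for each bit. In characteristic two, the Frobenius map makes these digits nearly independent of the coordinate system. It also lets one address serve all the digits. The tables have total size $m^{O(j+\log\log m)}$, which is $m^{O(j)}$ once $j\ge\log\log m$.

\paragraph{Phase 3 (Tensor product):}
We cover the $D$ variables by blocks, most of size $\poly(D/k)$, among which every monomial of degree $k$ can be distributed. Then we take the tensor product of the constructions for the blocks. A direct product would lose a constant factor in the query time for each block. We avoid this by fixing the number of factors that lie in the error subspaces, since an error can only increase that number.

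\subsubsection{A \texorpdfstring{$k$}{k}-d tree for few wildcards}

Let $p_v$ be the fraction of points that have the minority value in coordinate $v$. If $\sum_v\sqrt{p_v}=O(w)$, then half of the points nearly agree outside $O(c^2w)$ coordinates, and we set those points aside. Otherwise we split on a coordinate $v$ chosen with probability about proportional to $1/\sqrt{p_v}$. For every query, such a split does not increase the expected sum of $\sqrt{|X|}$ over the sets $X$ that the query visits.

\subsection{Further Discussion and Related Work}

\paragraph{Algebraic data structures.}
Kedlaya and Umans \cite{KU11} evaluate a single preprocessed polynomial in polylogarithmic time. The size of their tables is exponential in the number of variables, which is too much here. Larsen and Williams \cite{LW17} used offline OV to speed up online matrix-vector multiplication and partial match by subpolynomial factors. Alman and Vassilevska Williams \cite{AV26} recently gave a data structure for the entries of a thin matrix product, where both factors are known at preprocessing time.

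\paragraph{Earlier ideas that we use.}
The probabilistic polynomial is Razborov's \cite{Raz87}, applied as in \cite{AWY15}. Splitting a product according to which summand is chosen more often is the device behind the simultaneous-message protocol of Babai, G\'al, Kimmel and Lokam \cite{BGKL03} and the lemma of Croot, Lev and Pach \cite{CLP17}. Phase 1 uses Nisan--Wigderson designs \cite{NW94}, in a role like that of the nearly disjoint directions in the Ruzsa--Szemer\'edi graphs of Fischer et al.\ \cite{FLN02}. Restricting a tensor product to one level of a grading is standard in the study of matrix multiplication \cite{CW90}, and we apply Kronecker products by Yates's method \cite{Yat37}. Recovering isolated items from hashed buckets is standard in streaming \cite{CM05}. Randomized $k$-d trees were used for this problem by Chan \cite{Cha19}, and structured subsets are set aside in \cite{CIP02,GGKS26}.

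\paragraph{What we do not prove.}
Our preprocessing fails with small probability, whereas the data structure of \cite{AJW25} never errs. Our cost per reported match is $w^{O(\log\log w)}$, whereas \cite{AJW25} state a constant cost. The hidden constants are large. We prove no lower bound, and we do not settle whether query time $n^{0.99}$ is possible in space $2^{o(d)}$ when $d=\omega(\log n)$.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation and defines lookup gadgets. Section~\ref{sec:gadget} constructs them (Phases 1 and 2), and Section~\ref{sec:batch} turns them into a data structure for polynomials (Phase 3). Section~\ref{sec:tree} gives the dimension reduction. Section~\ref{sec:pm} proves the main theorem.

\section{Preliminary}\label{sec:prelim}

\paragraph{Notations.}
Logarithms are in base two, $\N$ includes $0$, $[m]=\{1,\dots,m\}$, and $[a:b]=\{a,\dots,b\}$. For a set $I$ we write $y^I=\prod_{t\in I}y_t$. For a tuple $\ell=(\ell_1,\dots,\ell_h)$ and $b\in\N^h$, we write $\ell^b=\prod_u\ell_u^{b_u}$ and $|b|=\sum_ub_u$. A \emph{form} is a homogeneous polynomial, and $0$ counts as a form of every degree.

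We use the following standard tail bounds (see \cite{Hoe63}).

\begin{fact}\label{fact:tail}
Let $Z$ be a sum of $r$ independent random variables with values in $[0,1]$.
\begin{enumerate}
\item For $a\ge0$, both $\Pr[Z\ge\E Z+a]$ and $\Pr[Z\le \E Z-a]$ are at most $e^{-2a^2/r}$.
\item $\Pr[Z\le\E Z/2]\le e^{-\E Z/8}$. This also holds when $Z$ is hypergeometric.
\item For $M\ge\E Z$, we have $\Pr[|Z-\E Z|\ge M/2]\le2e^{-M/12}$.
\end{enumerate}
\end{fact}

\subsection{Data structure problems}
We work on a word RAM with words of $\Theta(\log n)$ bits, and measure space in words. In Section~\ref{sec:batch}, words are long enough to address the memory used. We treat $n$ as an upper bound on the number of points and assume that $\log n$ and $c$ are integers. Rounding them up affects only constants. We write $n_y$ for the number of points that match $y$. The \emph{decision} query asks whether $n_y>0$, and the \emph{reporting} query asks for the indices of all matches.

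\subsection{Lookup gadgets}
Let $\F$ be a finite field and let $\Sigma$ be a finite set. Fix \emph{address maps} $\ad_\alpha:\{0,1\}^m\to\Sigma$ for $\alpha\in[R]$. A \emph{table} is a function $\psi:[R]\times\Sigma\to\F$. A query $y\in\{0,1\}^m$ reads from it the vector
\[
\psi[y]=\big(\psi(\alpha,\ad_\alpha(y))\big)_{\alpha\in[R]}\in\F^R .
\]
This vector depends linearly on $\psi$.

\begin{definition}[Lookup gadget]\label{def:gadget}
An \emph{$(m,j)$-gadget} consists of address maps as above and a decomposition $\F^R=H\oplus G$ with $\dim H\ge R/2$, such that the following holds. For every $p\in H$ and every $I\subseteq[m]$ with $|I|\le j$, there is a table $\psi_{p,I}$ with
\[
\psi_{p,I}[y]\in y^I\,p+G\qquad\text{for all }y\in\{0,1\}^m .
\]
\end{definition}

By linearity, it suffices to give the tables for $p$ in a basis of $H$. In particular, a gadget over $\F$ yields a gadget over any extension of $\F$, with the same address maps.

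\section{Lookup Gadgets}\label{sec:gadget}

We build the gadget bottom-up, ending with Theorem~\ref{thm:gadget}. Fix $m\ge16$ and $j=\lceil\log\log m\rceil$. Let $\nu$ be the least power of two with $\nu\ge1250\ln(12mj)$, and set
\[
h=32\nu,\qquad K=2^{13},\qquad q_i=\nu K^i\quad(0\le i\le j),\qquad E=h^2q_j,\qquad \mu=\nu(K-1)/2 .
\]
Note that $h\le0.01\mu$. Let $\F$ be the smallest field with more than $E$ elements whose size has the form $2^{2^r}$. Then $h=O(\log m)$ and $\log|\F|=O(j+\log\nu)=O(j)$, so
\begin{equation}\label{eq:size}
|\F|^h=m^{O(j)}.
\end{equation}
We work in the polynomial ring $\cR=\F[\xi_1,\dots,\xi_h]$.

\subsection{Phase 1: Coordinate systems and addresses}

Each $t\in[m]$ will have a basis $\ell_t=(\ell_{t,1},\dots,\ell_{t,h})$ of the linear forms in $\cR$. For $p\in\cR$, write $p$ as a polynomial in $\ell_t$, and let $\deg_tp$ be its total degree in the first $\nu$ coordinates $\ell_{t,1},\dots,\ell_{t,\nu}$. We set $\deg_t0=-\infty$. This degree is additive on products, is at most the maximum on sums, and is at most the total degree.

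\begin{lemma}[Address polynomials]\label{lem:address}
There are bases $\ell_t$ and forms $f_{t,u}\in\cR$ of degree $\nu$, for $t\in[m]$ and $u\in[\nu]$, such that the forms $A^y_u=\sum_{t\in[m]}y_tf_{t,u}$ satisfy
\[
\deg_t\big(A_u^y-y_t\,\ell_{t,u}^\nu\big)\le\tfrac34\nu
\]
for all $y\in\{0,1\}^m$, $t\in[m]$ and $u\in[\nu]$.
\end{lemma}

\begin{proof}
{\bf The bases.}
By Fact~\ref{fact:tail}, a random word of $[16]^{2\nu}$ agrees with a fixed word in more than $\nu/4$ positions with probability at most $e^{-\nu/64}<1/m$. So we can greedily choose $m$ words, any two of which agree in at most $\nu/4$ positions. Identify $[2\nu]\times[16]$ with $[h]$. The graphs of these words are sets $S_1,\dots,S_m\subseteq[h]$ with $|S_t|=2\nu$ and $|S_t\cap S_{t'}|\le\nu/4$ for $t\ne t'$.

Let $C_t\subseteq\F^h$ be a Reed--Solomon code of dimension $\nu$ on the coordinates $S_t$, extended by zeros outside $S_t$. Let $W_t$ be the space of linear forms that vanish on $C_t$. Choose the basis $\ell_t$ so that $\ell_{t,\nu+1},\dots,\ell_{t,h}$ span $W_t$. Then:
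\begin{enumerate}
\item[(a)] If $v\notin S_t$, then $\xi_v\in W_t$, so $\deg_t\xi_v=0$.
\item[(b)] Any $\nu$ of the variables $\xi_v$ with $v\in S_t$, together with $W_t$, span all linear forms. This is because any $\nu$ symbols determine a codeword.
\end{enumerate}

{\bf The forms.}
Fix $t$ and $u$. We claim that for every $r\in[0:\nu]$,
\begin{equation}\label{eq:expand}
\ell_{t,u}^r=\sum_{T\subseteq S_t,\ |T|\le r}\xi^T\omega_T,
\end{equation}
where each $\omega_T$ is a form of degree $r-|T|$ with $\deg_t\omega_T\le0$. This is clear for $r=0$. To pass from $r<\nu$ to $r+1$, multiply each term by $\ell_{t,u}$. Since $|S_t\setminus T|\ge\nu$, property (b) lets us write $\ell_{t,u}$ as a combination of the $\xi_v$ with $v\in S_t\setminus T$, plus an element of $W_t$. This gives terms of the required shape.

Take $r=\nu$ in Eq.~\eqref{eq:expand}, and let $f_{t,u}$ be the sum of the terms with $|T|>\nu/2$. The remaining terms show that $\deg_t(f_{t,u}-\ell_{t,u}^\nu)\le\nu/2$. Now let $t'\ne t$. Every term of $f_{t,u}$ is divisible by more than $\nu/2-\nu/4$ variables $\xi_v$ with $v\notin S_{t'}$. By (a), $\deg_{t'}f_{t,u}\le\frac34\nu$. The lemma follows, because
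\[
A_u^y-y_t\ell_{t,u}^\nu=y_t(f_{t,u}-\ell_{t,u}^\nu)+\sum_{t'\ne t}y_{t'}f_{t',u}.\qedhere
\]
\end{proof}

\subsection{Phase 2: One digit per factor}

For $b\in\N^h$, let $\|b\|=b_1+\dots+b_\nu$, so that $\deg_t\ell_t^b=\|b\|$. For $i\in[0:j-1]$, the \emph{$i$-th digit} of $b$ is the vector $b^{(i)}=\lfloor b/q_i\rfloor\bmod K$, computed coordinatewise. Define
\[
V_{t,i}(a)=\spn\big\{\ell_t^b:\ \|b^{(i)}\|\le a\big\}\subseteq\cR .
\]
For $i\in[0:j]$, let $\cR_i=\F[\xi_1^{q_i},\dots,\xi_h^{q_i}]$. Since $q_i$ is a power of two, raising to the power $q_i$ is additive in $\cR$. Hence the $\ell_{t,u}^{q_i}$ and the $\xi_v^{q_i}$ span the same space, and
\begin{equation}\label{eq:frob}
\cR_i=\F[\ell_{t,1}^{q_i},\dots,\ell_{t,h}^{q_i}]\qquad\text{for every }t.
\end{equation}
We have $q_i\|b^{(i)}\|\le\|b\|$, and adding multiples of $q_{i+1}$ to the entries of $b$ does not change $b^{(i)}$. Together with Eq.~\eqref{eq:frob}, this gives
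\begin{equation}\label{eq:module}
\deg_tp\le aq_i\ \text{ and }\ p'\in\cR_{i+1}\quad\Longrightarrow\quad pp'\in V_{t,i}(a).
\end{equation}

Now fix a sequence $t_0,\dots,t_{j-1}\in[m]$, with repetitions allowed. A \emph{mixed monomial} is a form
\begin{equation}\label{eq:mixed}
M=\xi^{\sigma}\cdot\prod_{i=0}^{j-1}\ell_{t_i}^{\,q_i\beta_i}\cdot\xi^{q_j\tau},
\qquad \sigma\in[0:q_0-1]^h,\quad\beta_i\in[0:K-1]^h,\quad\tau\in\N^h .
\end{equation}
It uses a different coordinate system for each digit. The next lemma says that the other coordinate systems barely disturb a given digit.

\begin{lemma}[Mixed monomials]\label{lem:mixed}
The mixed monomials form a basis of $\cR$ over $\F$. If $p\in V_{t_i,i}(a)$, then every mixed monomial in the expansion of $p$ has $\|\beta_i\|\le a+h$.
\end{lemma}

\begin{proof}
The monomials $\xi^\sigma$ are a basis of $\cR$ as a free module over $\cR_0$. By Eq.~\eqref{eq:frob}, the forms $\ell_{t_i}^{q_i\beta}$ with $\beta\in[0:K-1]^h$ are a basis of $\cR_i$ over $\cR_{i+1}$. The monomials $\xi^{q_j\tau}$ are a basis of $\cR_j$ over $\F$. Bases multiply along a tower of free modules, which proves the first claim. It also shows that, for fixed $i$,
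\begin{itemize}
\item the \emph{lower parts} $\xi^\sigma\prod_{i'<i}\ell_{t_{i'}}^{q_{i'}\beta_{i'}}$ are a basis of $\cR$ over $\cR_i$, and
\item the \emph{upper parts} $\prod_{i'>i}\ell_{t_{i'}}^{q_{i'}\beta_{i'}}\cdot\xi^{q_j\tau}$ are a basis of $\cR_{i+1}$ over $\F$.
\end{itemize}

For the second claim, put $t=t_i$. We may assume that $p=\ell_t^b$ with $\|b^{(i)}\|\le a$. Write $b=b'+q_ib^{(i)}+q_{i+1}b''$, where $b'\in[0:q_i-1]^h$. The products $P\cdot\ell_t^{q_i\delta}$, with $P$ a lower part and $\delta\in\N^h$, are a basis of $\cR$ over $\F$ that consists of forms. The form $\ell_t^{b'}$ has degree less than $hq_i$, so its expansion in this basis only involves $|\delta|<h$. Therefore $p$ is a combination of products
\[
P\cdot\ell_t^{q_i(b^{(i)}+\delta)}\cdot\ell_t^{q_{i+1}b''}=P\cdot\ell_t^{q_i\beta}\cdot p',
\]
where $\beta=(b^{(i)}+\delta)\bmod K$ and $p'\in\cR_{i+1}$. Here $\|\beta\|\le\|b^{(i)}\|+|\delta|\le a+h$. Expanding $p'$ into upper parts finishes the proof.
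\end{proof}

For a polynomial $\Psi\in\cR[z_1,\dots,z_\nu]$, let $\Psi(A^y)\in\cR$ be the result of substituting $z_u=A_u^y$ for all $u$.

\begin{lemma}[Multiplying by query bits]\label{lem:flat}
Let $M$ be a mixed monomial with $\|\beta_i\|\le a$ for all $i$. There is a polynomial $\Psi_M\in\cR[z_1,\dots,z_\nu]$ such that, for every $y\in\{0,1\}^m$,
\[
\Psi_M(A^y)=y_{t_0}\cdots y_{t_{j-1}}\,M+\sum_{i=0}^{j-1}g_i,
\]
where each $g_i$ is a form of the same degree as $M$ that lies in $V_{t_i,i}(\frac78a+h)$.
\end{lemma}

\begin{proof}
{\bf One digit.}
Fix $i$, and put $t=t_i$ and $r=\|\beta_i\|$. Factor $M_i=\ell_t^{q_i\beta_i}$ as $M_i=\omega L_1\cdots L_r$, where $\deg_t\omega=0$ and $L_s=\ell_{t,u_s}^{q_i}$ for some $u_s\in[\nu]$. Define
\[
Z_s=z_{u_s}^{K^i},\qquad
\Pi_T=\prod_{s\in T}Z_s\prod_{s\in[r]\setminus T}(L_s-Z_s),\qquad
\Psi_i=\omega\sum_{T\subseteq[r],\ |T|>r/2}\Pi_T .
\]
Note that $\omega\sum_{T\subseteq[r]}\Pi_T=M_i$.

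Now substitute $z=A^y$. Each $Z_s$ becomes a form of degree $\nu K^i=q_i$, so $\Psi_i(A^y)$ is a form of the same degree as $M_i$. As $K^i$ is a power of two and $y_t\in\{0,1\}$,
\[
Z_s-y_tL_s=\big(A^y_{u_s}-y_t\ell_{t,u_s}^\nu\big)^{K^i}.
\]
By Lemma~\ref{lem:address}, this form has $\deg_t$ at most $\frac34q_i$. The difference $\Psi_i(A^y)-y_tM_i$ equals $\omega\sum_{|T|>r/2}\Pi_T$ if $y_t=0$, and it equals $-\omega\sum_{|T|\le r/2}\Pi_T$ if $y_t=1$. In either case, every $\Pi_T$ in the sum has at least $r/2$ factors equal to $\pm(Z_s-y_tL_s)$. Its other factors have $\deg_t$ at most $q_i$. Hence
\begin{equation}\label{eq:onedigit}
\deg_t\big(\Psi_i(A^y)-y_tM_i\big)\le\tfrac78rq_i\le\tfrac78aq_i .
\end{equation}

{\bf All digits.}
Let $\Psi_M=\xi^\sigma\cdot\prod_i\Psi_i\cdot\xi^{q_j\tau}$. By telescoping, the claimed identity holds with
\[
g_i=\Big(\xi^\sigma\prod_{i'<i}\Psi_{i'}(A^y)\Big)\cdot\Big(\Psi_i(A^y)-y_{t_i}M_i\Big)\cdot\Big(\xi^{q_j\tau}\prod_{i'>i}y_{t_{i'}}M_{i'}\Big).
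\]
This is a form of the same degree as $M$. Its first factor has total degree at most
\[
h(q_0-1)+\sum_{i'<i}h(K-1)q_{i'}<hq_i .
\]
By Eq.~\eqref{eq:onedigit}, the product of its first two factors has $\deg_{t_i}$ at most $(\frac78a+h)q_i$. Its third factor lies in $\cR_{i+1}$. So Eq.~\eqref{eq:module} gives $g_i\in V_{t_i,i}(\frac78a+h)$.
\end{proof}

\subsection{The overall gadget}

Let $\cP\subseteq\cR$ be the space of polynomials of total degree at most $E$, and let $R=\dim\cP=\binom{E+h}{h}$. Define
\[
H_0=\cP\cap\bigcap_{t,i}V_{t,i}(1.04\mu),\qquad G_0=\sum_{t,i}\big(\cP\cap V_{t,i}(0.96\mu)\big),
\]
where $t$ ranges over $[m]$ and $i$ over $[0:j-1]$.

\begin{lemma}[Digit sums concentrate]\label{lem:dim}
$(R-\dim H_0)+\dim G_0\le R/2$.
\end{lemma}

\begin{proof}
Fix $t$ and $i$. The forms $\ell_t^b$ with $|b|\le E$ are a basis of $\cP$. Call $b$ \emph{atypical} if $\|b^{(i)}\|$ differs from $\mu$ by at least $0.04\mu$. The codimension of $\cP\cap V_{t,i}(1.04\mu)$ in $\cP$, plus the dimension of $\cP\cap V_{t,i}(0.96\mu)$, is at most the number of atypical $b$ with $|b|\le E$.

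Being atypical depends only on $b\bmod q_j$. For a uniformly random residue class, $b^{(i)}$ is uniform in $[0:K-1]^h$. By Fact~\ref{fact:tail}, the fraction of atypical classes is at most
\[
2e^{-2(0.02\nu)^2/\nu}=2e^{-\nu/1250}\le\frac1{6mj}.
\]
Since $E/q_j=h^2$ and $R\ge E^h/h!$, the number of $b$ with $|b|\le E$ in any one class is at most
\[
\binom{h^2+h}{h}\le\frac{(h^2+h)^h}{h!}\le\frac{e\,h^{2h}}{h!}\le\frac{eR}{q_j^h}.
\]
So at most $eR/(6mj)$ of these vectors are atypical. Summing over the $mj$ pairs $(t,i)$ gives $eR/6<R/2$.
\end{proof}

\begin{theorem}[Lookup gadget]\label{thm:gadget}
For $m\ge16$ and $j=\lceil\log\log m\rceil$, there is an $(m,j)$-gadget with $R,|\Sigma|\le m^{O(j)}$, over a field whose size has the form $2^{2^r}$ and is at most $(\log m)^{O(1)}$. Bases of $H$ and $G$, and the tables $\psi_{p,I}$ for all $I$ and all basis vectors $p$ of $H$, can be constructed deterministically in time $m^{O(j)}$. Given $y$, all $R$ addresses can be computed in time $m^{O(j)}$.
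\end{theorem}

\begin{proof}
{\bf Construction.}
Let $H$ be a complement of $H_0\cap G_0$ in $H_0$. Then $H\cap G_0=0$, and $\dim H\ge R/2$ by Lemma~\ref{lem:dim}. Let $G\supseteq G_0$ be a complement of $H$ in $\cP$.

Since $|\F|>E$, no nonzero element of $\cP$ vanishes on all of $\F^h$. So there are points $\zeta_1,\dots,\zeta_R\in\F^h$ such that evaluation at these points is an isomorphism $\cP\to\F^R$. We identify the two spaces in this way. Set
\[
\Sigma=\F^\nu,\qquad\ad_\alpha(y)=\big(A_1^y(\zeta_\alpha),\dots,A_\nu^y(\zeta_\alpha)\big).
\]

Let $p\in H$ and $|I|\le j$. If $I$ is empty, take $\psi_{p,I}(\alpha,z)=p(\zeta_\alpha)$. Otherwise list $I$, with repetitions, as $t_0,\dots,t_{j-1}$, so that $y_{t_0}\cdots y_{t_{j-1}}=y^I$. Expand $p=\sum_Mc_MM$ in the mixed monomials for this sequence. They are forms, so every $M$ that occurs has degree at most $E$. Since $p\in H_0$, Lemma~\ref{lem:mixed} shows that every such $M$ has $\|\beta_i\|\le1.04\mu+h\le1.05\mu$ for all $i$. Apply Lemma~\ref{lem:flat} with $a=1.05\mu$, and define
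\[
\psi_{p,I}(\alpha,z)=\sum_Mc_M\Psi_M(\zeta_\alpha,z).
\]

{\bf Correctness.}
The vector $\psi_{p,I}[y]$ is the polynomial $\sum_Mc_M\Psi_M(A^y)\in\cP$. We have $\frac78\cdot1.05\mu+h<0.96\mu$, so all the forms $g_i$ from Lemma~\ref{lem:flat} lie in $G_0$. Hence $\psi_{p,I}[y]\in y^Ip+G$.

{\bf Cost.}
We have $R\le(E+1)^h\le|\F|^h$ and $|\Sigma|\le|\F|^h$, and Eq.~\eqref{eq:size} applies. There are $m^{O(j)}$ sets $I$. The greedy choice and the expansions in Lemma~\ref{lem:address}, and the sums over $T$ in Lemma~\ref{lem:flat}, each involve $2^{O(\nu)}=m^{O(1)}$ objects. Everything else is polynomial arithmetic and linear algebra in dimension $|\F|^{O(h)}=m^{O(j)}$.
\end{proof}

\section{From Lookup Gadgets to Polynomial Evaluation}\label{sec:batch}

This section carries out Phase 3. Let $C\ge16$ be a sufficiently large absolute constant. Let $k$ and $D$ be powers of two with $D\ge Ck$, and put
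\[
\Lambda=(D/k)^k\cdot D^{\log\log D}.
\]
We first cover the variables by blocks, so that a monomial can be distributed among the blocks even when many of them are unavailable.

\begin{lemma}[Blocks]\label{lem:blocks}
In expected time $\Lambda^{O(1)}$, one can construct sets $B_1,\dots,B_g\subseteq[D]$ of size at least $16$, grouped into at most $\log k+1$ levels, with the following properties. Let $j_s=\lceil\log\log|B_s|\rceil$.
\begin{enumerate}
\item $\sum_sj_s\log|B_s|=O(\log\Lambda)$. In particular, $g\le\poly(D)$.
\item Suppose that $U\subseteq[g]$ contains at least half of the indices of each level. Then every $I\subseteq[D]$ with $|I|\le k$ is a disjoint union of sets $I_s$, $s\in U$, with $I_s\subseteq B_s$ and $|I_s|\le j_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is one level for each $\kappa=k,k/2,k/4,\dots$, ending with the first $\kappa\le\sqrt D$. Level $\kappa$ receives at most $\kappa$ unassigned elements of $I$ and passes on at most $\kappa/2$. The last level passes on none.

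{\bf The last level} consists of $2\lceil\kappa/j\rceil$ copies of $[D]$, where $j=\lceil\log\log D\rceil$. Any half of them can absorb $\kappa$ elements. Since $\kappa\le\sqrt D$, this level contributes at most $4\kappa\log(D/\kappa)+2j\log D$ to the sum in Part 1.

{\bf Any other level} has $\rho=D/\kappa$ with $C\le\rho<\kappa$. Let $j=\lceil\log\log\rho^2\rceil$, so that $j\le\rho/4$. Take $g'=4\lceil\kappa/j\rceil$ independent uniformly random subsets of $[D]$ of size $\rho^2$.

For a set $T\subseteq[D]$ of size $\kappa/2$, call a block \emph{deficient} if it contains fewer than $j$ elements of $T$. The expected intersection has size $\rho/2$, so by Fact~\ref{fact:tail} a block is deficient with probability at most $e^{-\rho/16}$. The probability that some $T$ has at least $g'/4$ deficient blocks is therefore at most
\[
(2e\rho)^{\kappa/2}\cdot2^{g'}e^{-\rho g'/64}\le\big((2e\rho)^{j/8}\cdot2e^{-\rho/64}\big)^{g'}\le\frac12,
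\]
when $C$ is large enough. We check all sets $T$ in time $\Lambda^{O(1)}$, and resample until each has fewer than $g'/4$ deficient blocks.

We assign elements greedily. While more than $\kappa/2$ elements are unassigned, let $T$ consist of $\kappa/2$ of them. So far this level has used fewer than $\kappa/(2j)\le g'/8$ blocks, and fewer than $g'/4$ of its blocks are deficient for $T$. So some block of $U$ in this level is neither used nor deficient, and we assign $j$ elements of $T$ to it. This proves Part 2.

Such a level contributes $2g'j\log\rho\le16\kappa\log(D/\kappa)$ to the sum in Part 1. The sum of $\kappa\log(D/\kappa)$ over all levels is $O(k\log(D/k))$, so Part 1 follows.
\end{proof}

\begin{theorem}[Evaluating many polynomials at one point]\label{thm:batch}
Let $k$ and $D$ be powers of two with $D\ge Ck$. There is a data structure that supports the following operations, and whose answers are always correct.
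\begin{itemize}
\item {\bf Preprocess:} Given $N$ multilinear polynomials of degree at most $k$ in $\F_2[y_1,\dots,y_D]$, preprocess them using space and expected time $N\Lambda^{O(1)}$.
\item {\bf Query:} Given $y\in\F_2^D$, output their $N$ values at $y$ in worst-case time $N\cdot D^{O(\log\log D)}+\Lambda^{O(1)}$.
\end{itemize}
\end{theorem}

\begin{proof}
Take the blocks of Lemma~\ref{lem:blocks}. For each $s$, take the $(|B_s|,j_s)$-gadget of Theorem~\ref{thm:gadget} on the variables in $B_s$, and denote its components by $R_s,\Sigma_s,H_s,G_s$. The fields of size $2^{2^r}$ are nested, so we may regard all the gadgets as gadgets over the largest of their fields, $\F$.

Use $[R_1]\times\dots\times[R_g]$ as the new index set and $\Sigma=\Sigma_1\times\dots\times\Sigma_g$ as the new address set. The address for $\alpha=(\alpha_1,\dots,\alpha_g)$ is the tuple of the addresses for the $\alpha_s$. By Part 1 of Lemma~\ref{lem:blocks}, both $R=\prod_sR_s$ and $|\Sigma|$ are at most $\Lambda^{O(1)}$.

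{\bf Output positions.}
For each $s$, form a basis of $\F^{R_s}$ from a basis of $H_s$, whose vectors we call \emph{good}, and a basis of $G_s$, whose vectors we call \emph{bad}. The tensors $b=b_1\otimes\dots\otimes b_g$ of these vectors are a basis of $\F^R$. Call $b$ \emph{admissible} if at least half of its factors in each level are good.

In a uniformly random basis tensor, the factors are good independently, each with probability at least $1/2$. So each level meets the condition with probability at least $1/2$, and at least $R/(2k)$ tensors are admissible. Hence there is $\theta\in[0:g]$ for which the set $\cB$ of admissible tensors with exactly $\theta$ bad factors has size
\[
|\cB|\ge\frac R{2k(g+1)}\ge\frac R{\poly(D)} .
\]

{\bf Preprocess.}
Let $b\in\cB$, and let $I\subseteq[D]$ with $|I|\le k$. Distribute $I$ by Part 2 of Lemma~\ref{lem:blocks} over the set $U$ of indices $s$ for which $b_s$ is good. Define the table
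\[
\psi_{b,I}(\alpha,z)=\prod_{s\in U}\psi_{b_s,I_s}(\alpha_s,z_s)\cdot\prod_{s\notin U}b_s(\alpha_s).
\]
Split the polynomials into $\lceil N/|\cB|\rceil$ batches of size $|\cB|$, padding with zero polynomials. Index the polynomials of a batch as $P_b=\sum_Ic_{b,I}\,y^I$ for $b\in\cB$. For this batch, store the single table
\[
\phi=\sum_{b\in\cB}\ \sum_{|I|\le k}c_{b,I}\,\psi_{b,I}.
\]
There are at most $(eD/k)^k$ sets $I$, so each batch takes time and space $\Lambda^{O(1)}$.

{\bf Query.}
For each batch, read $\phi[y]\in\F^R$ and expand it in the tensor basis. For each $b\in\cB$, output the coefficient of $b$.

{\bf Correctness.}
The vector $\psi_{b,I}[y]$ is a tensor product. Its factor at $s\notin U$ is the bad vector $b_s$. Its factor at $s\in U$ is $y^{I_s}b_s$ plus a combination of bad vectors. Multiplying out,
\[
\psi_{b,I}[y]=y^I\,b+(\text{a combination of basis tensors with more than $\theta$ bad factors}).
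\]
No tensor with more than $\theta$ bad factors is in $\cB$. So the coefficient of $b\in\cB$ in $\phi[y]$ is $\sum_Ic_{b,I}\,y^I=P_b(y)$.

{\bf Query time.}
Computing the addresses of all the gadgets takes time $D^{O(\log\log D)}$. Reading $\phi[y]$ then takes time $R\poly(D)$. The change of basis is a Kronecker product of precomputed $R_s\times R_s$ matrices. We apply them one at a time, using $O(R\sum_sR_s)=R\cdot D^{O(\log\log D)}$ field operations. So one batch costs $|\cB|\cdot D^{O(\log\log D)}$, and all batches together cost $(N+|\cB|)\cdot D^{O(\log\log D)}$. Since $|\cB|\le\Lambda^{O(1)}$, this is the stated bound.
\end{proof}

\section{Reduction from Few Wildcards to Few Dimensions}\label{sec:tree}

A \emph{search tree} is a rooted tree whose leaves, called \emph{cells}, partition the dataset into nonempty sets. It has two kinds of internal nodes.
\begin{itemize}
\item A \emph{split node} has a coordinate $v$ and two children, which receive the points with $x_v=0$ and the points with $x_v=1$. A query $y$ enters the child $y_v$, or both children if $y_v=\star$.
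\item An \emph{extraction node} has one or two children, and a query enters all of them.
\end{itemize}
A query therefore reaches every cell that contains a match.

\begin{theorem}[Dimension reduction]\label{thm:tree}
Let $c\ge2$ and $w=c\log n$. Given $n$ points in $\{0,1\}^d$, one can build in time $O(nd\log n)$ a random search tree with $O(n)$ nodes and depth at most $d+\log n+1$, such that:
\begin{enumerate}
\item Every cell $X$ comes with a set $A_X$ of at most $2^{12}c^2w$ coordinates, and the points of $X$ agree outside $A_X$.
\item Every fixed query with at most $w$ wildcards reaches at most $4n^{0.55}$ cells in expectation.
\end{enumerate}
\end{theorem}

\begin{proof}
{\bf Construction.}
Let $\Phi=2^{10}c^2$ and $r=8w/\Phi$. We build the tree for a nonempty set $X$ recursively. Let $x^*$ be the coordinatewise majority of $X$, and let $p_v\le1/2$ be the fraction of points of $X$ with $x_v\ne x_v^*$. Put $\omega_v=\lceil1/\sqrt{p_v}\rceil$ if $p_v>0$, and $\omega_v=0$ otherwise. Then
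\begin{equation}\label{eq:weights}
\sqrt{p_v}\le\omega_vp_v\qquad\text{and}\qquad\omega_v\sqrt{p_v}\le2 .
\end{equation}
\begin{enumerate}
\item If $\sum_v\omega_vp_v\ge4w$, choose $v$ with probability proportional to $\omega_v$. Create a split node for $v$, and recurse on both parts.
\item Otherwise, let $A=\{v:p_v\ge\Phi^{-2}\}$. Let $X'$ consist of the points that differ from $x^*$ in at most $r$ coordinates outside $A$. Create an extraction node. Its first child is a \emph{trie} for $X'$: we keep splitting on any coordinate outside $A$ on which the current points disagree. The leaves of the trie are cells, each with the set $A$. If $X\setminus X'$ is nonempty, the second child is built recursively on it.
\end{enumerate}

{\bf Size of the cells.}
In Step 2, Eq.~\eqref{eq:weights} gives $\sum_v\sqrt{p_v}<4w$. Hence $|A|\le4w\Phi=2^{12}c^2w$, which is Part 1. Also $\sum_{v\notin A}p_v\le4w/\Phi=r/2$. By Markov's inequality, $|X'|\ge|X|/2$.

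{\bf Extraction nodes reached.}
Fix a query, and let $Y$ be its set of wildcards. We show by induction on $|X|$ that, starting at the node for $X$, it reaches at most $4\sqrt{|X|}$ extraction nodes in expectation.

In Step 2 the expectation is at most $1+4\sqrt{|X|/2}\le4\sqrt{|X|}$. This includes the case $|X|=1$.

In Step 1, suppose that $v$ is chosen. The two children have $p_v|X|$ and $(1-p_v)|X|$ points, and both are nonempty. If $v\notin Y$, the query enters one of them, which has at most $(1-p_v)|X|$ points. So by induction, the expectation given $v$ is at most $4\sqrt{|X|}$ times
\[
\sqrt{1-p_v}+1_{v\in Y}\sqrt{p_v}\ \le\ 1-\frac{p_v}2+1_{v\in Y}\sqrt{p_v}.
\]
The average of this factor under the weights $\omega_v$ is at most $1$, because
\[
\sum_{v\in Y}\omega_v\sqrt{p_v}\le2w\le\frac12\sum_v\omega_vp_v .
\]

{\bf Cells reached in one trie.}
Map each cell reached in the trie to the set of coordinates in $Y\setminus A$ on which its points differ from $x^*$. This set has at most $r$ elements. The map is injective: two reached cells differ on the coordinate of their lowest common ancestor, and this coordinate lies in $Y\setminus A$. So the number of cells reached in the trie is at most
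\[
\sum_{i\le r}\binom wi\le\Big(\frac{ew}r\Big)^r\le\Phi^{8w/\Phi}=n^{(10+2\log c)/(128c)}\le n^{0.05}.
\]
Each extraction node has one trie, so Part 2 follows.

{\bf Cost.}
No coordinate is split twice on a path. A path has at most $\log n+1$ extraction nodes, since each passes at most half of its points to the recursion. This bounds the depth. There are at most $n$ cells and at most $n$ extraction nodes, so there are $O(n)$ nodes.

We maintain the number of ones in each coordinate. At a split node, we recount the smaller child and obtain the counts of the larger one by subtraction. At an extraction node, we recount everything. Each point is recounted $O(\log n)$ times, at a cost of $O(d)$ each time. The remaining work is $O(d\log n)$ per node, plus $O(1)$ for each point at each node on its path. The total is $O(nd\log n)$.
\end{proof}

\section{Data Structure for Partial Match with \texorpdfstring{$w$}{w} Wildcards}\label{sec:pm}

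We first use Theorem~\ref{thm:batch} to handle a single cell, and then combine the cells by Theorem~\ref{thm:tree}.

\begin{lemma}[Partial match in low dimension]\label{lem:dense}
Let $k$, $D$ and $\Lambda$ be as in Section~\ref{sec:batch}, and let $2\le n\le2^D$. A set of $N\le n$ points of dimension at most $D/2$ can be preprocessed using space and expected time $N\Lambda^{O(1)}$, so that with probability at least $1-n^{-4}$ the following holds for all patterns $y$. The $N_y$ matches of $y$ are reported in time
\[
(N2^{-k}+N_y)\cdot D^{O(\log\log D)}+\Lambda^{O(1)},
\]
and the decision query is answered within the same bound without the term $N_y$.
\end{lemma}

\begin{proof}
Encode a pattern $y$ by at most $D$ bits $z_{v,\beta}=1_{y_v=\beta}$, where $\beta\in\{0,1\}$. A point $x$ matches $y$ exactly when $z_{v,1-x_v}=0$ for all $v$. For independent uniform bits $r_{i,v}$, consider the degree-$k$ polynomial over $\F_2$
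\[
Q_x(z)=\prod_{i=1}^k\Big(1+\sum_vr_{i,v}\,z_{v,1-x_v}\Big).
\]
If $x$ matches $y$, then $Q_x(z)=1$. Otherwise $Q_x(z)=1$ with probability $2^{-k}$. The multilinear expansion of $Q_x$ can be computed in time $\Lambda^{O(1)}$.

{\bf Preprocess.}
Label the points $1,\dots,N$, using $D+1$ bits per label. For every power of two $B\in[1:64N]$, perform $4D$ independent \emph{trials}. A trial draws fresh polynomials $Q_x$ and puts each point into one of $B$ buckets, uniformly and independently. For each bucket and each bit position, it forms the sum of $Q_x$ over the points of the bucket whose label has a one in that position. For each $B$, store the resulting $O(BD^2)$ polynomials by Theorem~\ref{thm:batch}. Also store a sample of $S=100D2^k$ points, drawn uniformly with replacement. The total cost is $N\Lambda^{O(1)}$.

{\bf Query.}
Count the number $Z$ of sampled points that match $y$, and put $t=\max(2NZ/S,\ N2^{-k})$. Let $B\ge1$ be the least power of two with $B\ge8t$. Since $t\le2N$, we have $B\le64N$. Evaluate all the polynomials stored for $B$. Each bucket of each trial gives a string of $D+1$ bits. If this string is a label, check directly whether that point matches $y$. Output the matches found, without duplicates.

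For the decision query, answer yes at once if $Z>0$, and otherwise proceed as above.

{\bf Correctness.}
Let $\theta=\max(N_y,N2^{-k})$. Apply Part 3 of Fact~\ref{fact:tail} with $M=S\theta/N\ge100D$, and take a union bound over the at most $2^D$ patterns. Except with probability $2^{D+1}e^{-100D/12}\le n^{-5}$, every pattern has $|NZ/S-N_y|<\theta/2$. In that case $\theta\le t\le3\theta$, and so $B\ge8\theta$.

Now fix a pattern $y$, a match $x$, and a stored value $B\ge8\theta$. In one trial, the expected number of other points $x'$ in the bucket of $x$ with $Q_{x'}(z)=1$ is at most $(N_y+N2^{-k})/B\le1/4$. When there is no such point, the bucket spells the label of $x$. So all trials miss $x$ with probability at most $4^{-4D}$. There are at most $2^{3D}$ triples $(y,x,B)$. Hence the probability that any match is ever missed is at most $2^{-5D}\le n^{-5}$. The two failure probabilities add up to at most $n^{-4}$.

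{\bf Query time.}
Scanning the sample takes time $2^k\poly(D)\le\Lambda^{O(1)}$. By Theorem~\ref{thm:batch}, the rest takes time $B\cdot D^{O(\log\log D)}+\Lambda^{O(1)}$, where $B=O(t+1)=O(\theta+1)$. The decision query gets this far only if $Z=0$, and then $t=N2^{-k}$.
\end{proof}

\begin{theorem}[Data structure for partial match with up to $w$ wildcards]\label{thm:main}
For every constant $\epsilon>0$ there is a constant $\gamma>0$ with the following property. For all large enough $n$, all $2\le c\le2^{(\log n)^{0.49}}$ and all $d\le n$, there is a data structure for $\PM_{n,d,w}$ with $w=c\log n$ that has these guarantees.
\begin{itemize}
\item {\bf Preprocess:} It uses space $O(n^{1+\epsilon}+nd)$ and is built in expected time $O(n^{1+\epsilon}d)$. The construction succeeds with probability at least $1-1/n$.
\item {\bf Query:} If the construction succeeds, then a deterministic algorithm correctly answers every decision query with at most $w$ wildcards, in worst-case time
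\[
t_q=O\big(n^{1-\gamma/\log c}+d\,n^{0.6}\big).
\]
It answers every such reporting query in time $t_q+n_y\cdot w^{O(\log\log w)}$.
\end{itemize}
\end{theorem}

Taking $\epsilon=0.1$ and $d\le n^{0.1}$ gives Theorem~\ref{thm:main-informal}.

\begin{proof}
{\bf Parameters.}
We may assume that $\epsilon\le0.1$. Let $D$ be the least power of two with $D\ge2^{13}c^3\log n$, and note that $D=w^{O(1)}$. Let $k$ be the largest power of two with $k\le4\gamma\log n/\log c$, so that $k\ge2\gamma\log n/\log c$. For small $\gamma$ and large $n$, we have $k\ge1$ and $D\ge Ck$. Also $D/k\le2^{13}c^4/\gamma$, and therefore
\[
k\log(D/k)\le4\gamma\big(17+\log(1/\gamma)\big)\log n .
\]
The upper bound on $c$ gives
\[
\log D\cdot\log\log D=O\big((\log n)^{0.49}\log\log n\big)=o(\log n/\log c).
\]
So we can fix $\gamma$, depending only on $\epsilon$, such that for large $n$ the quantities in Lemma~\ref{lem:dense} satisfy
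\begin{equation}\label{eq:params}
\Lambda^{O(1)}\le n^{\epsilon/2}\qquad\text{and}\qquad2^{-k}\cdot D^{O(\log\log D)}\le n^{-\gamma/\log c}.
\end{equation}

{\bf Preprocess.}
Store the dataset once. Build $T=\lceil w\log(d+1)+3\log n\rceil=n^{o(1)}$ independent search trees by Theorem~\ref{thm:tree}. For every cell $X$ of every tree, store $A_X$ and apply Lemma~\ref{lem:dense} to the points of $X$ restricted to $A_X$. The lemma applies because $|A_X|\le2^{12}c^3\log n\le D/2$.

The cells of a tree partition the dataset. So by Eq.~\eqref{eq:params}, the space is $O(nd+Tn^{1+\epsilon/2})$ and the expected time is $O(Tnd\log n+Tn^{1+\epsilon/2})$. Both are within the stated bounds.

{\bf Query.}
Traverse each tree depth-first, and abandon it as soon as the query has reached more than $8n^{0.55}$ cells. If all trees are abandoned, declare that there is no match. Otherwise, take one tree that was not abandoned. For each reached cell $X$, check whether one point of $X$ matches $y$ outside $A_X$. If it does, pass the restriction of $y$ to $A_X$ to the data structure of that cell. Combine the answers of these cells.

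{\bf Correctness.}
A pattern that has a match is determined by that match and by its set of wildcards. So there are at most $n(d+1)^w$ such patterns. By Theorem~\ref{thm:tree} and Markov's inequality, a fixed pattern abandons each tree independently with probability at most $1/2$. Hence, except with probability $n(d+1)^w2^{-T}\le n^{-2}$, no pattern that has a match abandons all the trees.

There are at most $Tn$ cells, and the data structure of each fails with probability at most $n^{-4}$. The total failure probability is thus at most $n^{-2}+Tn^{-3}\le1/n$. Suppose that there is no failure. Every match lies in a reached cell, and the points of a cell $X$ agree outside $A_X$. So all queries are answered correctly.

{\bf Query time.}
Every node that a query enters lies on a path to a cell that it reaches. So the traversals and the checks outside the sets $A_X$ take time $O(Tn^{0.55}(d+\log n))=O(dn^{0.6})$. The cells that we query are disjoint, and there are at most $8n^{0.55}$ of them. By Lemma~\ref{lem:dense} and Eq.~\eqref{eq:params}, together they take time at most
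\[
n^{1-\gamma/\log c}+n_y\cdot D^{O(\log\log D)}+8n^{0.55+\epsilon/2}.
\]
The last term is $O(n^{0.6})$. The middle term is $n_y\cdot w^{O(\log\log w)}$, and it is absent for the decision query.
\end{proof}

\end{document}
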